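\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Sb}{\mathbb{S}}
\newcommand{\Lb}{\mathbb{L}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\Pb}{\mathbb{P}}
\newcommand{\f}{\varphi}
\newcommand{\e}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\Ent}{Ent}

\title[Polycrystals at positive temperature]{Linearised polycrystals and the Read--Shockley law at positive temperature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

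\begin{abstract}
We study the free energy of small angle grain boundaries in a two-dimensional system of edge dislocations in thermal equilibrium. The number, the positions and the Burgers vectors of the dislocations are free, no separation is assumed, and the volume is infinite.

We prove that the free energy of a polycrystal with misorientations of order $\theta$ obeys the Read--Shockley law $\theta|\log\theta|$. The prefactor is the minimal energy of the corresponding linearised polycrystal, multiplied by $(1-T/T_m)_+$, where $T_m$ is the Kosterlitz--Thouless melting temperature. The upper bound holds for all values of the parameters. The lower bound holds up to an error in the prefactor which tends to zero with the fugacity of the dislocations. This establishes, in the limit of small fugacity, a formula predicted by Fisher, Halperin and Morf in 1979.

\vskip .3truecm \noindent Keywords: Polycrystals, Dislocations, Read--Shockley law, Free energy, Multiscale analysis.
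\vskip .1truecm \noindent 2020 Mathematics Subject Classification: 74N05, 74N15, 82B24, 82D25, 49J45.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A metal is usually made of many grains, in each of which the same lattice appears with a different orientation. If the angle $\theta$ between two neighbouring grains is small, their common boundary is a row of edge dislocations, about $1/\theta$ lattice spacings apart. Read and Shockley \cite{RS} computed the energy of such a row. For a symmetric boundary and Burgers vectors of unit length, the leading term of the energy per unit length is
\[
\frac{Y}{8\pi}\,\theta|\log\theta|\,,
\]
where $Y$ is the planar Young modulus.

Much work has gone into deriving polycrystals from energy minimisation, without prescribing the position of the dislocations. Building on \cite{GLP}, Fanzon, Palombaro and Ponsiglione \cite{FPP} computed the $\Gamma$-limit of a planar system of well separated dislocations. Its plastic part is an anisotropic total variation $\int\f(Du)$ of the infinitesimal rotation angle $u$. For piecewise constant boundary data it has piecewise constant minimisers, which they call \emph{linearised polycrystals}. In nonlinear elasticity, Lauteri and Luckhaus \cite{LL} proved upper and lower bounds of order $\theta|\log\theta|$. Fortuna, Garroni and Spadaro \cite{FGS} turned these into a $\Gamma$-convergence result; see also \cite{ST}. Grabner and Theil \cite{GrT} obtained the sharp leading term for identical dislocations in a periodic strip.

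All these results concern zero temperature. Grains, however, form and coarsen at temperatures $T$ comparable with the melting point, where the relevant quantity is the \emph{free energy}. Each dislocation of the boundary can then move in a region of area $\theta^{-2}$, and gains the entropy $2|\log\theta|$. This led Fisher, Halperin and Morf \cite{FHM} to predict the surface tension
\begin{equation}\label{fhm}
\Big(\frac{Y}{8\pi}-2T\Big)\,\theta|\log\theta|=\Big(1-\frac{T}{T_m}\Big)\frac{Y}{8\pi}\,\theta|\log\theta|\,,\qquad T_m:=\frac{Y}{16\pi}\,.
\end{equation}
Here $T_m$ is exactly the temperature at which, according to \cite{KT,NH}, a planar crystal melts. We refer to \cite{Chui,ZN} for further physical discussion. On the rigorous side, long range order in the presence of thermal dislocations was proved in three dimensions in \cite{BCHMR,GiT}; the Read--Shockley computation in \cite{GiT} is again at zero temperature. We do not know of an earlier proof that the surface tension of a grain boundary is even positive at some $T>0$.

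The argument behind \eqref{fhm} ignores the main difficulty. At positive temperature the crystal contains dislocation pairs of all sizes, with positive density. They screen the boundary, and their total energy and entropy are proportional to the volume. The surface tension is thus a small difference between two extensive quantities, for a gas with long range interactions.

The purpose of this paper is to prove \eqref{fhm}, for boundaries of any orientation and for whole polycrystals. We use the classical dislocation gas of \cite{KT,NH}, with isotropic linear elasticity, square or triangular Burgers lattice, and core energy $E_c$. The misorientations, of order $\theta$, are imposed at finitely many points at mutual distance of order $N/\theta$. Thus $N$ is the order of the number of geometrically necessary dislocations. Let $F$ be the resulting excess free energy in infinite volume. Let $\W$ be the minimal energy of the corresponding linearised polycrystal. In units in which $Y=8\pi$, so that $T_m=1/2$, Theorem \ref{thm:main} states that
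\begin{equation}\label{intro main}
\Big(1-\frac T{T_m}-\delta\Big)\W\le\liminf\frac{F}{N|\log\theta|}\le\limsup\frac{F}{N|\log\theta|}\le\Big(1-\frac T{T_m}\Big)_+\W
\end{equation}
as $\theta\to0$ with $N\gg|\log\theta|$. The upper bound holds for all $T$ and $E_c$. The lower bound holds as soon as the fugacity $e^{-E_c/T}$ is below a threshold depending only on $\delta$. Some loss of this kind is expected, because thermal pairs lower the effective Young modulus. There is no upper bound on $N$. The result therefore covers both the scaling of \cite{FPP} and the thermodynamic limit of infinitely long boundaries (Corollary \ref{cor:tension}).

The lower bound rests on Theorem \ref{thm:comp}, which does not require small angles. It says that the free energy of \emph{any} configuration of imposed misorientations is at least $1-T/T_m-\delta$ times its ground state energy, up to an additive constant for each point. The proof starts from the inequalities of Regev and Stephens-Davidowitz \cite{RSD} for Gaussian sums over lattices, which were applied to planar spin systems in \cite{AHPS}. From them we deduce that a quadratic penalty on an integer charge may be replaced by the constraint that the charge vanishes, imposed with high probability (Lemma \ref{lem:dil}). Applied scale by scale, this removes the thermal pairs at no extensive cost. The organisation into isolated neutral clusters goes back to Fr\"ohlich and Spencer \cite{FS}; it was carried up to the sharp threshold, for the scalar Coulomb gas, by Marchetti and Klein \cite{MK}. A different comparison with percolation, based on Wells' inequality, is discussed in \cite{DEG}.

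We also need the ground state energy with its exact constant, which the bounds of \cite{LL,FGS} do not provide. We obtain it by merging clusters, in the spirit of the ball constructions of \cite{DGP,Gin}. As in \cite{LL}, one needs a test function which is constant near the dense clusters. We construct it by averaging over straight lines. Finally, the entropy in the upper bound is recovered by showing that the dislocations of the boundary can be located in spite of the thermal noise.

In Section \ref{sec:setting} we define the model. Section \ref{sec:prel} contains the inequalities for Gaussian sums, an energy estimate for isolated clusters, and the clustering procedure. In Section \ref{sec:comp} we compare the free energy with the ground state energy. In Section \ref{sec:poly} we prove \eqref{intro main}. Section \ref{sec:concl} lists what remains open.

\section{Setting of the problem}\label{sec:setting}

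Lengths are measured in lattice spacings. We write $J$ for the counter-clockwise rotation by $\pi/2$, $\nabla^\perp:=J\nabla$, and $B_r(z)$ for the open disc of centre $z$ and radius $r$.

The set $\Sb\subset\R^2$ of Burgers vectors is the square or the triangular lattice, with shortest vectors of length one. Every $\xi\in\R^2$ can be written as $\xi=t_1b_1+t_2b_2$, where $b_1,b_2$ are consecutive unit vectors of $\Sb$ and $t_1,t_2\ge0$. We set $\f(\xi):=t_1+t_2$. This is the norm whose unit ball is the convex hull of the unit vectors of $\Sb$. If $\xi\in\Sb$, then $t_1,t_2$ are integers and $b_1\cdot b_2\ge0$, so that
\begin{equation}\label{phi psi}
\f(\xi)\le|\xi|^2\qquad\text{for every }\xi\in\Sb\,.
\end{equation}
Hence $\f$ is the relaxation of the self-energy $|\xi|^2$ which appears in \cite{GLP,FPP}. We will use the polygon
\[
\K:=\{g\in\R^2\colon Jg\cdot\xi\le\f(\xi)\text{ for all }\xi\in\R^2\}\,.
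\]
If $V$ is its set of vertices, then $\f(Jv)=\max_{g\in V}g\cdot v$.

We describe the elastic energy through Airy stress functions. Let
\[
\X:=\{\chi\in H^2_{\rm loc}(\R^2)\colon\nabla^2\chi\in L^2\}\,,\qquad\|\chi\|^2:=\frac1{4\pi}\int_{\R^2}|\nabla^2\chi|^2\,dx\,.
\]
For a compactly supported $\eta\in H^{-2}(\R^2)$, with Fourier transform $\hat\eta(k)=\la\eta,e^{-ik\cdot x}\ra$, set
\begin{equation}\label{energy}
\E(\eta):=\sup_{\chi\in\X}\big\{2\la\eta,\chi\ra-\|\chi\|^2\big\}=\frac1\pi\int_{\R^2}\frac{|\hat\eta(k)|^2}{|k|^4}\,dk\,.
\end{equation}
This is finite if and only if $\eta$ vanishes on affine functions. In that case $|\la\eta,\chi\ra|\le\E(\eta)^{1/2}\|\chi\|$, and the supremum is attained at a solution of $\Delta^2\chi=4\pi\eta$. If $\la\eta,\chi\ra=\int\nabla^\perp\chi\cdot d\mu$, then $\E(\eta)$ is the usual minimal elastic energy of the strains $\beta$ with $\operatorname{Curl}\beta=\mu$, in an isotropic medium with $Y=8\pi$ (see \cite{NH}).

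Fix a radial $\varrho\in C_c^\infty(B_{1/2}(0))$ with $\varrho\ge0$ and $\int\varrho=1$. A dislocation with Burgers vector $Q$, centre $z$ and core size $r$ is the distribution
\[
\la[Q]_{z,r},\chi\ra:=Q\cdot\int_{\R^2}\nabla^\perp\chi(z+ry)\,\varrho(y)\,dy\,.
\]
On an affine function $\chi$ it takes the value $Q\cdot\nabla^\perp\chi$, whatever $z$ and $r$ are.

Misorientations are imposed by a \emph{source}, that is, a nonzero measure
\[
\sigma=\sum_{i=1}^qs_i\,\delta_{z_i}\qquad\text{with}\qquad\sum_is_i=0\,,\quad B(\sigma):=J\sum_is_iz_i\in\Sb\,.
\]
It forces the rotation of the lattice to change by the angle $s_i$ along a loop around $z_i$. In other words, $z_i$ is a wedge disclination at which a grain boundary of misorientation $s_i$ ends. For instance, $\sigma=\theta(\delta_{z_2}-\delta_{z_1})$ imposes a boundary between $z_1$ and $z_2$, and $B(\sigma)$ is its total Burgers vector according to Frank's formula. Nothing is prescribed about the shape or the structure of the boundary. Remark \ref{rem:fpp} relates sources to the boundary conditions of \cite{FPP}.

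A configuration of dislocations is a finitely supported map $b\colon\Z^2\to\Sb$. Fix $E_c>0$, write $|b|^2:=\sum_x|b(x)|^2$, and set
\[
\eta(b,t):=\sum_x[b(x)]_{x,1}-t\sigma\,,\qquad H(b,t):=\E(\eta(b,t))+E_c|b|^2\,.
\]
The value $t=1$ corresponds to the polycrystal and $t=0$ to the single crystal. The energy is finite exactly when $\sum_xb(x)=tB(\sigma)$. On the space of real pairs $(b,t)$ satisfying this condition, $H$ is a positive definite quadratic form. For $T>0$ and a finite nonempty set $\Lambda\subset\Z^2$ we define
\[
\mathcal Z_\Lambda(t):=\sum_{b\in\Sb^\Lambda}e^{-H(b,t)/T}\,,\qquad F_\Lambda(\sigma):=-T\log\frac{\mathcal Z_\Lambda(1)}{\mathcal Z_\Lambda(0)}\,.
\]
By Remark \ref{rem:mono} below, $F_\Lambda$ is nonnegative and decreases as $\Lambda$ increases. The \emph{free energy} and the \emph{ground state energy} of $\sigma$ are
\[
F(\sigma):=\lim_{\Lambda\uparrow\Z^2}F_\Lambda(\sigma)\,,\qquad H_{\min}(\sigma):=\inf_bH(b,1)\,.
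\]

Until the end of Section \ref{sec:comp}, the letter $C$ denotes constants depending only on $\Sb$ and $\varrho$.

\section{Preliminaries}\label{sec:prel}

\subsection{Gaussian sums over lattices}

Let $A$ be a positive definite quadratic form on a finite dimensional space. Let $\Lb$ be a lattice in this space, not necessarily of full rank. For a discrete set $U$ write $G(U):=\sum_{v\in U}e^{-A(v)}$. Part (i) of the next lemma is classical, and parts (ii) and (iii) are from \cite{RSD}. We include the short proof.

\begin{lemma}\label{lem:rsd}
For all vectors $v,w$ the following hold.
\begin{itemize}
\item[(i)] $G(\Lb+v)\le G(\Lb)$. If $S$ is a linear functional with $S^2\le cA$, then $\sum_{y\in\Lb}e^{S(y)-A(y)}\le e^{c/4}G(\Lb)$.
\item[(ii)] $2\,G(\Lb+v)\,G(\Lb+w)\le G(\Lb)\big(G(\Lb+v+w)+G(\Lb+v-w)\big)$.
\item[(iii)] The ratio $G(\Lb+v)/G(\Lb)$ does not increase if a nonnegative quadratic form is added to $A$.
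\end{itemize}
\end{lemma}

\begin{proof}
The first claim in (i) follows from the Poisson summation formula in the span of $\Lb$. The second follows from the first by completing the square.

For $y\in\Lb+v$ and $y'\in\Lb+w$ put $a:=y+y'$ and $a':=y-y'$. Then $A(y)+A(y')=\frac12(A(a)+A(a'))$. The pair $(a,a')$ ranges over the disjoint union of the sets $(U+v+w)\times(U+v-w)$, with $U\in\Lb/2\Lb$. Setting $h_U(v):=\sum_{a\in U+v}e^{-A(a)/2}$, we get
\[
G(\Lb+v)G(\Lb+w)=\sum_Uh_U(v+w)\,h_U(v-w)\,.
\]
In particular $\sum_Uh_U(v)^2=G(\Lb+v)G(\Lb)$, and (ii) follows from $2hh'\le h^2+h'^2$.

Now take $w=0$ and let $A'$ be a nonnegative form. Then $A'(y)-A'(y')$ is the associated bilinear form evaluated at $(a,a')$. Hence
\[
\sum_{y,y'}e^{-A(y)-A(y')}\big(A'(y)-A'(y')\big)=\sum_UA'\Big(\sum_{a\in U+v}e^{-A(a)/2}a\Big)\ge0\,.
\]
So the logarithmic derivative of the ratio in (iii) in the direction $A'$ is nonpositive.
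\end{proof}

Suppose now that $t$ is a linear functional taking integer values on $\Lb$, and set
\[
f(\Lb,A):=\frac{G(\Lb\cap\{t=1\})}{G(\Lb\cap\{t=0\})}\,.
\]
By Lemma \ref{lem:rsd}, $0\le f\le1$, and $f$ decreases if $A$ increases on the span of $\Lb$.

\begin{remark}\label{rem:mono}
We have $F_\Lambda=-T\log f(\Lb,H/T)$ for
\begin{equation}\label{lattice}
\Lb:=\Big\{(b,t)\in\Sb^\Lambda\times\Z\colon\sum_xb(x)=tB(\sigma)\Big\}\,.
\end{equation}
Therefore $F_\Lambda\ge0$, and $F_\Lambda/T$ is nonincreasing in $T$. Adding $s|b(x)|^2$ to the form and letting $s\to\infty$ removes the site $x$. Thus $F_\Lambda$ is nonincreasing in $\Lambda$.
\end{remark}

The next lemma replaces a penalty by a random constraint. Set $\vartheta:=\sum_{g\in\Sb}e^{-|g|^2}$.

\begin{lemma}[Random neutrality]\label{lem:dil}
Let $Q$ be a linear map with $Q(\Lb)\subset\Sb$. Let $K\ge0$ and $\vartheta e^{-K}\le p\le1$. Then
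\[
f\big(\Lb,A+(K+1)|Q|^2\big)\le(1-p)\,f(\Lb\cap\ker Q,A)+p\,f(\Lb,A)\,.
\]
\end{lemma}

\begin{proof}
For $i\in\{0,1\}$ and $g\in\Sb$ let $G_i(g):=G(\Lb\cap\{t=i,\,Q=g\})$. Put $f_s:=f(\Lb,A+s|Q|^2)$ and $f_\infty:=G_1(0)/G_0(0)=f(\Lb\cap\ker Q,A)$. Lemma \ref{lem:rsd} (ii), applied to the lattice $\Lb\cap\{t=0,\,Q=0\}$, gives
\[
d(g):=\tfrac12\big(G_1(g)+G_1(-g)\big)-f_\infty G_0(g)\ge0\,.
\]
(This is trivial if $G_1(0)$ or $G_0(g)$ vanishes.) Moreover $d(0)=0$, and
\[
f_s-f_\infty=\frac{\sum_{g\ne0}d(g)\,e^{-s|g|^2}}{\sum_gG_0(g)\,e^{-s|g|^2}}\,.
\]
The numerator for $s=K+1$ is at most $e^{-K}$ times the numerator for $s=1$. The denominator is at least $G_0(0)$ for $s=K+1$. For $s=1$ it is at most $\vartheta G_0(0)$, by Lemma \ref{lem:rsd} (i). Hence
\[
f_{K+1}-f_\infty\le p\,(f_1-f_\infty)\le p\,(f_0-f_\infty)\,.\qedhere
\]
\end{proof}

\subsection{Self-energy of isolated clusters}

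\begin{lemma}\label{lem:test}
Let $z,Q\in\R^2$, $r>0$ and $\lambda:=\log(d/r)\ge3$. There is a smooth function $\chi$ which vanishes outside $B_d(z)$, equals $J^TQ\cdot(x-z)$ in $B_r(z)$, and satisfies
\[
\|\chi\|^2\le\frac{|Q|^2}\lambda\Big(1+\frac C\lambda\Big)\,,\qquad|\nabla\chi(x)|\le\frac{C|Q|}\lambda\Big(1+\log_+\frac d{|x-z|}\Big)\,.
\]
In particular $\nabla^\perp\chi=Q$ in $B_r(z)$.
\end{lemma}

\begin{proof}
Choose $h$ decreasing from $1$ at $\log r$ to $0$ at $\log d$, with $|h'|\le1/(\lambda-1)$ and $\int(h'')^2\le C/\lambda^2$. Let $\chi(x):=J^TQ\cdot(x-z)\,h(\log|x-z|)$. Then $\Delta\chi=J^TQ\cdot(x-z)\,(h''+2h')/|x-z|^2$, so that
\[
\|\chi\|^2=\frac1{4\pi}\int(\Delta\chi)^2\,dx=\frac{|Q|^2}4\int\big((h'')^2+4(h')^2\big)\,.
\]
Both estimates follow.
\end{proof}

We now show that spreading out isolated clusters releases their self-energy, and leaves the rest of the energy almost unchanged.

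\begin{lemma}\label{lem:smear}
There are constants $\lambda_*$ and $C_1$ with the following property. Let $\lambda:=\log(L/r)\ge\lambda_*$, and let $I\subset\R^2$ be a finite set such that the discs $B_{L/2}(z)$, $z\in I$, are disjoint. Let $\eta=\eta_{\rm out}+\sum_{z\in I}\eta_z$ have finite energy. Assume that $\eta_{\rm out}$ vanishes in these discs, that $\eta_z$ is supported in $B_{2r}(z)$, and that $\eta_z$ agrees with $[Q_z]_{z,1}$ on affine functions. Then $\eta':=\eta_{\rm out}+\sum_z[Q_z]_{z,L/4}$ satisfies
\[
\E(\eta)\ge\big(1-C_1\lambda^{-1/2}\big)\Big(\E(\eta')+\lambda\sum_{z\in I}|Q_z|^2\Big)\,.
\]
\end{lemma}

\begin{proof}
Call $\Theta$ the last bracket; we may assume $\Theta>0$. Let $\chi$ be optimal for $\eta'$ in \eqref{energy}. Then $\la\eta',\cdot\ra$ is the scalar product with $\chi$, and $\|\chi\|^2=\E(\eta')$. In $B_{L/2}(z)$ we have $\Delta^2\chi=4\pi[Q_z]_{z,L/4}$, whose right-hand side is smooth at scale $L$. By interior regularity,
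\[
a_z:=L\sup_{B_{L/4}(z)}|\nabla^2\chi|\le C\big(\|\nabla^2\chi\|_{L^2(B_{L/2}(z))}+|Q_z|\big)\,,
\]
so that $\sum_za_z^2\le C\Theta$.

Let $\chi^{\rm aff}_z$ be the first order Taylor polynomial of $\chi$ at $z$. Let $\zeta_z$ be a cut-off at scale $r$, equal to $1$ in $B_{3r}(z)$ and supported in $B_{4r}(z)$. Let $\chi_z$ be given by Lemma \ref{lem:test} for the vector $Q_z$ and the radii $3r$ and $L/4$. We test $\eta$ with
\[
\tilde\chi:=\chi-\sum_z\zeta_z(\chi-\chi^{\rm aff}_z)+\lambda\sum_z\chi_z\,.
\]
This function equals $\chi$ near the support of $\eta_{\rm out}$, and is affine in each $B_{3r}(z)$. Hence
\[
\la\eta,\tilde\chi\ra=\la\eta_{\rm out},\chi\ra+\sum_zQ_z\cdot\nabla^\perp\chi(z)+\lambda\sum_z|Q_z|^2\ge\Theta-\sum_z|Q_z|a_z\ge(1-C\lambda^{-1/2})\Theta\,.
\]
By Taylor's formula, $\|\sum_z\zeta_z(\chi-\chi_z^{\rm aff})\|^2\le C(r/L)^2\Theta$. The scalar product of $\chi$ and $\chi_z$ equals $\la[Q_z]_{z,L/4},\chi_z\ra$, which is at most $C|Q_z|^2/\lambda$ by the gradient bound in Lemma \ref{lem:test}. Since the $\chi_z$ have disjoint supports,
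\[
\Big\|\chi+\lambda\sum_z\chi_z\Big\|^2\le\E(\eta')+(\lambda+C)\sum_z|Q_z|^2\le(1+C/\lambda)\Theta\,.
\]
Thus $\|\tilde\chi\|^2\le(1+C/\lambda)\Theta$, and we conclude by $\E(\eta)\ge\la\eta,\tilde\chi\ra^2/\|\tilde\chi\|^2$.
\end{proof}

\subsection{The clustering procedure}\label{sec:cluster}

Given $\gamma\in(0,1/2]$ and a large $L_0$, set
\[
L_{j+1}:=L_j^{1+\gamma}\,,\qquad\lambda_j:=\log\frac{L_{j+1}}{L_j}=\gamma\log L_j\,,\qquad\e_j:=C_1\lambda_j^{-1/2}\,.
\]
The $\lambda_j$ grow geometrically. For fixed $\gamma$, the product $\Pi:=\prod_{j\ge0}(1-\e_j)$ therefore tends to $1$ as $L_0\to\infty$. We always take $L_0$ so large that $\lambda_0\ge\lambda_*$ and $L_1\ge100L_0$.

Fix a source $\sigma$ and a finite set $Z_0\subset\Z^2$. At stage $j$ we have a set $Z_j\subset Z_0$ of \emph{particles}, pairwise disjoint \emph{clusters} $\mathcal C_j(z)\ni z$ for $z\in Z_j$, and a set $P_j\subset Z_0$ of \emph{absorbed} sites. Initially $\mathcal C_0(z)=\{z\}$ and $P_0=\emptyset$.

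To pass to stage $j+1$, consider the graph whose vertices are the particles and the $q$ points of the source. Two vertices are joined if their distance is at most $L_{j+1}$. Let $I_j$ be the set of isolated particles. A minimal edge cover, chosen by a fixed rule, partitions the non-isolated vertices into stars with at least two vertices each. We proceed as follows.
\begin{itemize}
\item A star containing no point of the source becomes one particle, placed at the centre of the star. Its cluster is the union of the clusters in the star.
\item The clusters in a star containing a point of the source are added to the absorbed set.
\item Each particle of $I_j$ is either \emph{kept}, with its cluster, or \emph{deleted}. The rule for this choice will be specified in each application.
\end{itemize}
Once $L_{j+1}$ exceeds the diameter of the configuration, the number of particles is at least halved at each stage. So after finitely many stages no particle is left. Then $Z_0$ is the disjoint union of the deleted clusters and of the final absorbed set $P$.

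Let $(b,t)$ be a real pair of finite energy with $b$ supported in $Z_0$. The charge of a particle is $Q_j(z):=\sum_{x\in\mathcal C_j(z)}b(x)$, and its cluster is \emph{neutral} if $Q_j(z)=0$. We define distributions $\eta_j$, linear in $(b,t)$, as sums of one piece for each particle and one piece for the source. At stage $0$ these pieces are $[b(z)]_{z,1}$ and $-t\sigma$. In passing to stage $j+1$ we make three operations:
\begin{itemize}
\item the pieces in a star without points of the source are added together;
\item the pieces of absorbed particles are added to the source piece;
\item the piece of each $z\in I_j$ is replaced by $[Q_j(z)]_{z,L_{j+1}/4}$.
\end{itemize}
We will only continue with pairs for which the deleted clusters are neutral, so that their pieces are zero.

By induction, the piece of $z\in Z_j$ and the cores of the sites of $\mathcal C_j(z)$ lie in $B_{2L_j}(z)$. Likewise the source piece and the cores of the sites of $P_j$ lie in $\bigcup_iB_{3L_j}(z_i)$. Hence Lemma \ref{lem:smear} applies with $r=L_j$ and $L=L_{j+1}$. If the clusters deleted before stage $j$ are neutral, it gives
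\begin{equation}\label{rg}
\E(\eta_j)\ge(1-\e_j)\Big(\E(\eta_{j+1})+\lambda_j\sum_{z\in I_j}|Q_j(z)|^2\Big)\,.
\end{equation}
If all deleted clusters are neutral, we also have
\begin{equation}\label{perf}
H(b,t)\ge\Pi\,H(b1_P,t)\,.
\end{equation}
To see this, let $b_j$ be $b$ with the clusters deleted before stage $j$ removed. Apply Lemma \ref{lem:smear} to $\eta(b_j,t)$, taking as $I$ the particles deleted at stage $j$. Their charges vanish, so $\E(\eta(b_j,t))\ge(1-\e_j)\E(\eta(b_{j+1},t))$. Iterating gives \eqref{perf}.

\section{Free energy and ground state energy}\label{sec:comp}

In this section we prove that, below the melting temperature, thermal fluctuations lower the energy of a source at most by a fixed factor. The estimate is uniform in the size and in the strength of the source.

\begin{theorem}\label{thm:comp}
For every $\delta\in(0,1)$ there is $\Gamma(\delta)<\infty$ with the following property. If $E_c\ge\Gamma(\delta)T$, then every source $\sigma$ with $q$ points satisfies
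\[
(1-2T-\delta)H_{\min}(\sigma)-qT\le F(\sigma)\le H_{\min}(\sigma)\,.
\]
\end{theorem}

\begin{proof}
For the upper bound, fix $\xi\in\Sb^\Lambda$ with $H(\xi,1)<\infty$ and write $b=\xi+b'$ in $\mathcal Z_\Lambda(1)$. Averaging over $b'$ and $-b'$ and using $\cosh\ge1$, we get $\mathcal Z_\Lambda(1)\ge e^{-H(\xi,1)/T}\mathcal Z_\Lambda(0)$.

For the lower bound we may assume $2T+\delta<1$, since $F\ge0$. We fix $\Lambda$ and estimate $f(\Lb,H/T)$, with $\Lb$ as in \eqref{lattice}. The proof is divided into four steps.

\medskip\noindent\textbf{Step 1.} \emph{Choice of the parameters.}
\medskip

\noindent Set $\kappa:=2T+\delta/2$, $a:=\delta/4$ and $\gamma:=a/10$. Note that $\kappa/T\ge2+\delta$. We take $L_0$ large, depending only on $\delta$, and in particular such that $\Pi\ge1-\delta/16$. Then
\begin{equation}\label{par}
\kappa\Pi/T\ge2+3a\,,\qquad(1-\kappa)\Pi\ge1-2T-\delta\,.
\end{equation}
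Define
\[
p_*:=\vartheta^{-1}L_0^{-2-a}\,,\qquad K_*:=\log(\vartheta/p_*)\,,\qquad p_j:=e^{-(2+2a)\lambda_j}\,.
\]
For large $L_0$ we have $p_j\ge\vartheta e^{1-(2+3a)\lambda_j}$. We set $\Gamma(\delta):=2(K_*+2)/\delta$, so that $\kappa E_c/T\ge K_*+2$.

Take independent coins indexed by $(*,z)$ and $(j,z)$, for $z\in\Z^2$ and $j\ge0$. They \emph{fail} with probability $p_*$ and $p_j$ respectively. Let $Z_0$ be the set of $z\in\Lambda$ whose coin $(*,z)$ fails. Run the procedure of Section \ref{sec:cluster}, keeping $z\in I_j$ if and only if the coin $(j,z)$ fails. We write $\Ex$ for the expectation over the coins.

\medskip\noindent\textbf{Step 2.} \emph{Reduction to a random sublattice.}
\medskip

\noindent Let $\Lb_j\subset\Lb$ consist of the pairs such that $b$ is supported in $Z_0$ and all clusters deleted before stage $j$ are neutral. On the span of $\Lb_j$ consider the positive definite form
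\[
A_j:=\frac{\kappa_j}T\,\E(\eta_j)+\frac{1-\kappa}T\,H+|b|^2\,,\qquad\kappa_j:=\kappa\prod_{i<j}(1-\e_i)\,.
\]
The form $A_0$ makes sense on the whole span of $\Lb$, with $\eta_0=\eta(b,t)$. There $H/T\ge A_0+(K_*+1)|b|^2$. We use the monotonicity of $f$, and then Lemma \ref{lem:dil} once for each of the maps $Q=b(z)$, $z\in\Lambda$. At each application the penalties not yet used are included in $A$. This gives
\[
f(\Lb,H/T)\le\Ex f(\Lb_0,A_0)\,.
\]
By \eqref{rg} and \eqref{par}, on the span of $\Lb_j$ we have
\[
A_j\ge A_{j+1}+(2+3a)\lambda_j\sum_{z\in I_j}|Q_j(z)|^2\,.
\]
The set $I_j$ and the maps $Q_j(z)$ are determined by the coins of the earlier stages. Apply Lemma \ref{lem:dil} once for each $z\in I_j$, with $K+1=(2+3a)\lambda_j$ and $p=p_j$. We find that $f(\Lb_j,A_j)$ is at most the average of $f(\Lb_{j+1},A_{j+1})$ over the coins of stage $j$.

The number of stages is bounded in terms of $\Lambda$ and $\sigma$. Denoting the final lattice and form by $\Lb_\infty$ and $A_\infty$, we conclude that
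\begin{equation}\label{red}
f(\Lb,H/T)\le\Ex f(\Lb_\infty,A_\infty)\,.
\end{equation}

\medskip\noindent\textbf{Step 3.} \emph{Cancellation of the deleted clusters.}
\medskip

\noindent By \eqref{perf} and \eqref{par}, on the span of $\Lb_\infty$ we have
\[
A_\infty\ge\frac{1-2T-\delta}T\,H(b1_P,t)+|b1_P|^2+|b1_{Z_0\setminus P}|^2\,.
\]
The lattice $\Lb_\infty$ is the product of a lattice for $(b1_P,t)$ and a lattice for $b1_{Z_0\setminus P}$. The form on the right-hand side splits in the same way. When we compute $f$ with this form, the second factor therefore cancels between numerator and denominator. The remaining denominator is at least $1$, because of the term $b=0$. Hence
\begin{equation}\label{canc}
\begin{aligned}
f(\Lb_\infty,A_\infty)&\le e^{-(1-2T-\delta)H_{\min}/T}\sum_{b\in\Sb^P}e^{-|b|^2}\\
&=e^{-(1-2T-\delta)H_{\min}/T}\,\vartheta^{\#P}\,.
\end{aligned}
\end{equation}

\medskip\noindent\textbf{Step 4.} \emph{The absorbed set is small.}
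\medskip

\noindent We claim that $\Ex\,\vartheta^{\#P}\le e^q$. Together with \eqref{red} and \eqref{canc}, this proves the theorem.

We record the history of a particle by a weighted tree. The only $0$-tree at $z\in\Z^2$ consists of the coin $(*,z)$, and has weight $\vartheta p_*$. A $(j+1)$-tree at $z$ is of one of two types:
\begin{itemize}
\item a $j$-tree at $z$ together with the coin $(j,z)$; the weight is multiplied by $p_j$;
\item a $j$-tree at $z$ together with a nonempty family of $j$-trees at distinct other sites within distance $L_{j+1}$ of $z$; the weights are multiplied together.
\end{itemize}
Let $\pi_j$ be the total weight of the $j$-trees at a given site. A disc of radius $L_{j+1}$ contains at most $9L_{j+1}^2$ sites, so
\[
\pi_0=L_0^{-2-a}\,,\qquad\pi_{j+1}\le\pi_j\big(p_j+e^{9L_{j+1}^2\pi_j}-1\big)\,.
\]
Suppose that $\pi_j\le L_j^{-2-a}$. Since $\gamma=a/10$ and $L_0$ is large, the last bracket is at most
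\[
L_j^{-\gamma(2+2a)}+18L_j^{2\gamma-a}\le L_j^{-\gamma(2+a)}\,.
\]
By induction, $\pi_j\le L_j^{-2-a}$ for all $j$.

A particle absorbed at stage $j$ lies within distance $2L_{j+1}$ of the source, and its history is a $j$-tree. The histories of all absorbed particles form a forest with at most one tree for each pair $(j,z)$. All coins in this forest have failed. They are pairwise distinct, because particles of the same stage have distinct positions. The coins of type $(*,z)$ in the forest correspond to the sites of $P$. So, for a given forest, the probability that it occurs, multiplied by $\vartheta^{\#P}$, is at most the product of the weights of its trees. Summing over forests, we obtain
\[
\Ex\,\vartheta^{\#P}\le\prod_{j\ge0}(1+\pi_j)^{25qL_{j+1}^2}\le\exp\Big(25q\sum_{j\ge0}L_j^{2\gamma-a}\Big)\le e^q
\]
for $L_0$ large. This proves the claim.
\end{proof}

\section{Linearised polycrystals at positive temperature}\label{sec:poly}

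Fix distinct points $x_1,\dots,x_q\in\R^2$ and nonzero numbers $\alpha_1,\dots,\alpha_q$ with $\sum_i\alpha_i=0$. Define
\begin{equation}\label{W}
\begin{aligned}
\W&:=\min\Big\{\sum_{i,i'}w_{ii'}\,\f\big(J(x_{i'}-x_i)\big)\colon w_{ii'}\ge0,\ \sum_{i'}(w_{i'i}-w_{ii'})=\alpha_i\Big\}\\
&\phantom{:}=\max\Big\{\sum_i\alpha_ic_i\colon c_i-c_{i'}\le\f\big(J(x_i-x_{i'})\big)\text{ for all }i,i'\Big\}\,.
\end{aligned}
\end{equation}
The equality is linear programming duality.

\begin{remark}\label{rem:fpp}
Let $\Omega$ be a bounded convex domain with outer normal $\nu$. Let $u_0$ be a piecewise constant function on $\partial\Omega$ which jumps by $\alpha_i$ at $x_i\in\partial\Omega$ in the counter-clockwise direction. Then
\[
\W=\min_{u\in BV(\Omega)}\Big\{\int_\Omega\f(Du)+\int_{\partial\Omega}\f\big((u-u_0)\nu\big)\,ds\Big\}\,,
\]
which is the minimum problem for linearised polycrystals in \cite[Section 6]{FPP}. This is the known equivalence between least gradient and transport problems \cite{GRS,DS}, and we use it only to interpret $\W$.
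\end{remark}

For $\theta\in(0,1)$ and $N>0$, set $D:=N/\theta$. We consider sources
\begin{equation}\label{sigma}
\sigma_{\theta,N}=\theta\sum_{i=1}^q\alpha_i\,\delta_{z_i}\,,\qquad|z_i-Dx_i|\le C_0/\theta\,,
\end{equation}
with $C_0$ fixed. The freedom in $z_i$ only serves to ensure $B(\sigma_{\theta,N})\in\Sb$, which can always be achieved by moving $z_1$. All limits in this section are taken in the regime
\begin{equation}\label{regime}
\theta\to0\,,\qquad\frac N{|\log\theta|}\to\infty\,.
\end{equation}
In macroscopic units the lattice spacing is $\e=1/D$, so that $\theta=\e N$. Thus \eqref{regime} contains the whole range $|\log\e|\ll N\ll1/\e$.

The main result of the paper is the following.

\begin{theorem}\label{thm:main}
Let $T>0$ and $E_c>0$. In the regime \eqref{regime} the following hold.
\begin{itemize}
\item[(i)] \textnormal{(Ground state)} $\displaystyle\lim\frac{H_{\min}(\sigma_{\theta,N})}{N|\log\theta|}=\W$.
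\item[(ii)] \textnormal{(Liminf inequality)} If $\delta\in(0,1)$ and $E_c\ge\Gamma(\delta)T$, then
\[
\liminf\frac{F(\sigma_{\theta,N})}{N|\log\theta|}\ge(1-2T-\delta)\,\W\,.
\]
\item[(iii)] \textnormal{(Limsup inequality)}
\[
\limsup\frac{F(\sigma_{\theta,N})}{N|\log\theta|}\le(1-2T)_+\,\W\,.
\]
\end{itemize}
\end{theorem}

Consider in particular a single boundary of unit normal $\nu$. This corresponds to $q=2$, $\alpha_2=-\alpha_1=1$ and $J(x_2-x_1)=\nu$, so that $\W=\f(\nu)$. Let $\tau^-(\theta,\nu)$ and $\tau^+(\theta,\nu)$ be the lower and upper limits of $F/D$ as the length $D$ tends to infinity, with $\theta$ fixed. A diagonal argument gives the following consequence of Theorem \ref{thm:main}.

\begin{corollary}[Thermal Read--Shockley law]\label{cor:tension}
If $E_c\ge\Gamma(\delta)T$, then for every unit vector $\nu$
\[
(1-2T-\delta)\,\f(\nu)\le\liminf_{\theta\to0}\frac{\tau^-(\theta,\nu)}{\theta|\log\theta|}\le\limsup_{\theta\to0}\frac{\tau^+(\theta,\nu)}{\theta|\log\theta|}\le(1-2T)_+\,\f(\nu)\,.
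\]
The last inequality holds for all $T$ and $E_c$.
\end{corollary}

In the rest of the section we write $\ell:=|\log\theta|$ and $\sigma:=\sigma_{\theta,N}$. Constants may now depend also on the $x_i$, the $\alpha_i$ and $C_0$. We write $C_\delta$ if they depend on $\delta$ as well.

\subsection{Liminf inequality}

By Theorem \ref{thm:comp}, statement (ii) follows from the lower bound in (i). To prove the latter, we test the dislocations with an almost optimal potential for \eqref{W}. Dense clusters can carry a large Burgers vector at a low cost, so the potential must be constant near them. The next lemma provides such a potential, however the clusters are arranged.

\begin{lemma}\label{lem:cal}
Let $\delta\in(0,1/10)$, $r:=3\theta^{-1+2\delta}$ and $R:=\theta^{-1+\delta}$. Let $\mathcal Y\subset\R^2$ be a set of $M\ge1$ points with $MR\le\delta D$. If $\theta$ and $1/N$ are small enough in terms of $\delta$, there is $\chi\in\X\cap C^1(\R^2)$ such that
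\begin{itemize}
\item[(a)] $\nabla\chi=0$ in $B_r(y)$ for every $y\in\mathcal Y$;
\item[(b)] $\nabla\chi\in(1+C\delta)\K$ everywhere;
\item[(c)] $\la\sigma,\chi\ra\ge(\W-C\delta)N$;
\item[(d)] $\|\chi\|^2\le C_\delta(1+M/\ell)$.
\end{itemize}
\end{lemma}

\begin{proof}
\textbf{Step 1.} \emph{Modification of linear functions.}
\medskip

\noindent Let $h(s):=\min\{1,\log_+(R/s)/\log(R/r)\}$. For a unit vector $\omega$ and $s\in\R$ set
\[
f_\omega(s):=\max_{y\in\mathcal Y}h(|s-\omega\cdot y|)\,.
\]
Then $0\le f_\omega\le1$ and $\int f_\omega\le2MR$. The function $f_\omega$ is the trace on a line of the maximum of $M$ radial functions in the plane, each with Dirichlet integral $2\pi/\log(R/r)$. Since $\log(R/r)\ge\delta\ell/2$, the trace inequality gives
\begin{equation}\label{half}
\int_\R|k|\,|\hat f_\omega(k)|^2\,dk\le\frac{CM}{\delta\ell}\,.
\end{equation}

For a vertex $g\in V$ of $\K$, let $\mathcal A_g$ be the arc of unit vectors forming an angle at most $\delta$ with $g$. Set
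\[
u_g(x):=\frac{|g|}{2\sin\delta}\int_{\mathcal A_g}\int_0^{\omega\cdot x}\big(1-f_\omega(s)\big)\,ds\,d\omega\,.
\]
The normalisation is such that $u_g(x)=g\cdot x$ if $f_\omega$ is replaced by $0$. Hence
\begin{equation}\label{close}
|u_g(x)-g\cdot x|\le CMR\le C\delta D\qquad\text{for all }x\in\R^2\,.
\end{equation}
The gradient of $u_g$ is an average of the vectors $\frac{\delta|g|}{\sin\delta}(1-f_\omega(\omega\cdot x))\,\omega$. It therefore belongs to $(1+C\delta)\K$, and it vanishes in every $B_r(y)$.

Each entry of $\nabla^2u_g$ has the form $v(x)=\int_{\mathcal A_g}v_\omega(\omega\cdot x)\,d\omega$, where $v_\omega$ is a multiple of $f_\omega'$ with coefficient at most $C/\delta$. In polar coordinates, $\hat v(k\omega)=2\pi\hat v_\omega(k)/|k|$ for $\omega\in\mathcal A_g$ and $k\in\R$, and $\hat v=0$ in all other directions. By Plancherel's theorem,
\[
\int_{\R^2}|v|^2\,dx=\int_{\mathcal A_g}\int_\R\frac{|\hat v_\omega(k)|^2}{|k|}\,dk\,d\omega\,.
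\]
Together with \eqref{half}, this gives $\|u_g\|^2\le C_\delta M/\ell$.

\medskip\noindent\textbf{Step 2.} \emph{Construction of the potential.}
\medskip

\noindent Let $(c_i)$ be a maximiser in \eqref{W}. For $s=(s_g)\in\R^V$ put
\[
\Psi_0(s):=\min\Big\{\max_ic_i\,,\ \min_i\Big(c_i+\max_{g\in V}(s_g-g\cdot x_i)\Big)\Big\}\,.
\]
At $s=(g\cdot x_i)_{g\in V}$ this function takes the value $c_i$. It is constant where $\max_gs_g\ge C$. Almost everywhere, its gradient is zero or a coordinate unit vector. Let $\Psi$ be a mollification of $\Psi_0$ at scale $\delta$. Then
\[
\partial_g\Psi\ge0\,,\qquad\sum_g\partial_g\Psi\le1\,,\qquad|\Psi-\Psi_0|\le C\delta\,,\qquad|\nabla^2\Psi|\le C/\delta\,.
\]
Define $\chi:=D\,\Psi\big((u_g/D)_{g\in V}\big)$.

Since $\nabla\chi=\sum_g\partial_g\Psi\,\nabla u_g$, properties (a) and (b) hold. By \eqref{sigma} and \eqref{close}, $|\chi(z_i)-Dc_i|\le C\delta D$, which gives (c). Again by \eqref{close}, $\chi$ is constant outside $B_{CD}(0)$. Inside this disc, $|\nabla^2\chi|\le\sum_g|\nabla^2u_g|+C/(\delta D)$. This proves (d).
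\end{proof}

\begin{proof}[Proof of the lower bound in Theorem \ref{thm:main} (i), and of (ii)]
Let $b$ be a configuration with $H:=H(b,1)\le\W N\ell$; for other configurations there is nothing to prove. Fix $\delta\in(0,1/10)$. Let $\gamma\le\delta$ be a parameter to be chosen at the end, and take $L_0$ such that $\Pi\ge1-\delta$. The constants $C$ and $C_\delta$ below do not depend on $\gamma$ or $L_0$.

Run the clustering procedure with $Z_0:=\operatorname{supp}b$, deleting an isolated particle if and only if its cluster is neutral. Iterating \eqref{rg}, we obtain
\begin{equation}\label{iter}
\E(\eta_j)+\sum_{i<j}\lambda_i\sum_{z\in I_i}|Q_i(z)|^2\le\frac H{1-\delta}\qquad\text{for every }j\,.
\end{equation}

\medskip\noindent\textbf{Step 1.} \emph{Few particles are non-isolated.}
\medskip

\noindent Let $n_j$ be the number of particles at stage $j$. Among them, let $m_j$ be the number of non-isolated ones and $k_j$ the number of those which are isolated and kept. Then
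\[
n_{j+1}\le k_j+\frac{m_j}2\le n_j-\frac{m_j}2\,.
\]
Since $m_j\le n_j$, we deduce $\lambda_{j+1}n_{j+1}\le\frac34\lambda_jn_j+2\lambda_jk_j$. A kept particle has $|Q_j(z)|\ge1$, so $\sum_j\lambda_jk_j\le2H$ by \eqref{iter}. Moreover $n_0\le H/E_c$.

Let $j_0$ and $j_1$ be the first indices with $L_j\ge\theta^{-\delta/4}$ and $L_j\ge\theta^{-\delta}$ respectively. Let $j_2$ be the last index with $L_j\le\theta^{-1+2\delta}$. Summing the recursion and using $j_0\to\infty$, we get for small $\theta$
\[
\sum_{j\ge j_0}\lambda_jn_j\le4\Big(\frac34\Big)^{j_0}\lambda_0n_0+8\sum_j\lambda_jk_j\le CN\ell\,.
\]
The sequence $n_j$ is nonincreasing, and $\sum_{j_0\le j<j_1}\lambda_j\ge\delta\ell/2$. Hence $n_{j_1}\le CN/\delta$. For $j_1\le j<j_2$ we have $\lambda_j\le\gamma\ell$, and $\sum_{j\ge j_1}m_j\le2n_{j_1}$. Therefore
\begin{equation}\label{few}
\sum_{j_1\le j<j_2}\lambda_jm_j\le\frac{C\gamma}\delta N\ell\,,\qquad(1-5\delta)\ell\le\sum_{j_1\le j<j_2}\lambda_j\le\ell\,.
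\end{equation}

\medskip\noindent\textbf{Step 2.} \emph{The isolated particles carry the grain boundaries.}
\medskip

\noindent Fix $j_1\le j<j_2$. Let $\mathcal Y$ consist of the non-isolated particles of stage $j$ and of the points $z_i$. Then $M\le m_j+q\le CN/\delta$, so that $MR\le CD\theta^\delta/\delta\le\delta D$ for small $\theta$. Let $\chi$ be given by Lemma \ref{lem:cal}.

Apart from $-\sigma$, the source piece and the pieces of the non-isolated particles are finite sums of dislocations. These are supported within distance $3L_j\le r$ of $\mathcal Y$, so by (a) they vanish on $\chi$. Using (b), (c) and \eqref{phi psi}, we get
\[
\la\eta_{j+1},\chi\ra=\sum_{z\in I_j}\big\la[Q_j(z)]_{z,L_{j+1}/4},\chi\big\ra-\la\sigma,\chi\ra\le(1+C\delta)\sum_{z\in I_j}|Q_j(z)|^2-(\W-C\delta)N\,.
\]
On the other hand, by \eqref{iter}, (d) and Young's inequality,
\[
|\la\eta_{j+1},\chi\ra|\le C_\delta\big(N(\ell+m_j)\big)^{1/2}\le\delta N+C_\delta(\ell+m_j)\,.
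\]
Consequently
\[
\sum_{z\in I_j}|Q_j(z)|^2\ge(\W-C\delta)N-C_\delta(\ell+m_j)\,.
\]

\medskip\noindent\textbf{Step 3.} \emph{Conclusion.}
\medskip

\noindent Multiply the last inequality by $\lambda_j$ and sum over $j_1\le j<j_2$. By \eqref{iter} and \eqref{few},
\[
H\ge(\W-C\delta)N\ell-C_\delta(\ell^2+\gamma N\ell)\,.
\]
Choose $\gamma$ such that $C_\delta\gamma\le\delta$, and recall that $\ell/N\to0$. As $\delta$ is arbitrary, we obtain $\liminf H_{\min}/(N\ell)\ge\W$. Statement (ii) now follows from Theorem \ref{thm:comp} and $F\ge0$.
\end{proof}

\subsection{Limsup inequality}

\begin{proof}[Proof of the upper bound in Theorem \ref{thm:main} (i), and of (iii)]
Here constants may also depend on $T$, $E_c$ and $\delta$. We proceed in four steps.

\medskip\noindent\textbf{Step 1.} \emph{A random polycrystal.}
\medskip

\noindent Take a minimiser $(w_{ii'})$ in \eqref{W}. Write $J(x_{i'}-x_i)=t_1b_1+t_2b_2$ as in the definition of $\f$. Join $x_i$ to $x_{i'}$ by the broken line with sides $t_1J^Tb_1$ and $t_2J^Tb_2$, and give it the weight $w_{ii'}$. Subdivide at all intersections, and add with signs the weights of overlapping pieces. We obtain finitely many oriented segments $\Sigma_p$, meeting only at endpoints. Each has a weight $w_p>0$ and a direction $J^T\beta_p$, where $\beta_p$ is a unit vector of $\Sb$. Moreover
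\[
\sum_pw_p\big(\delta_{{\rm end}(\Sigma_p)}-\delta_{{\rm start}(\Sigma_p)}\big)=\sum_i\alpha_i\delta_{x_i}\,,\qquad\sum_pw_p|\Sigma_p|\le\W\,.
\]

Cut each dilated segment $D\Sigma_p$ into consecutive steps of length $1/(\theta w_p)$, discarding the last incomplete one. Label the steps by $h=1,\dots,n$; then $n\le\W N$. If the step $h$ lies in $D\Sigma_p$ and goes from $v_h$ to $v_h'$, set
\[
\beta^h:=\beta_p\,,\qquad\sigma_h:=\theta w_p(\delta_{v_h'}-\delta_{v_h})\,.
\]
Then $B(\sigma_h)=\beta^h$, and $\la\sigma_h,\chi\ra$ is the mean value of $\beta^h\cdot\nabla^\perp\chi$ along the step. The remainder $\sigma':=\sigma-\sum_h\sigma_h$ is a sum of boundedly many terms $s(\delta_{v'}-\delta_v)$, with $|s|\le C\theta$, $|v'-v|\le C/\theta$ and $|v|\le CD$. In particular, $B(\sigma')$ is a bounded element of $\Sb$.

The midpoints of the steps are at mutual distance at least $R:=c/\theta$, for some $c>0$. Let $U_h$ be the set of sites within distance $R/10$ of the midpoint of the step $h$. Then $\log\#U_h=2\ell+O(1)$. Choose independent uniformly distributed points $y_h\in U_h$. Fix also a site $y_0$ with $|y_0|\le CD$, at distance at least $R$ from all midpoints. We define the random configuration
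\[
\xi:=B(\sigma')1_{\{y_0\}}+\sum_{h=1}^n\beta^h1_{\{y_h\}}\,.
\]

\medskip\noindent\textbf{Step 2.} \emph{Its energy.}
\medskip

\noindent We have $\eta(\xi,1)=\eta'+\sum_h\eta^h$, where $\eta':=[B(\sigma')]_{y_0,1}-\sigma'$ and $\eta^h:=[\beta^h]_{y_h,1}-\sigma_h$. All these distributions vanish on affine functions, and
\[
|\hat\eta'(k)|\le C\min\{D|k|^2,|k|,1\}\,,\qquad|\hat\eta^h(k)|\le\min\Big\{\frac{C|k|^2}\theta\,,\ |\beta^h\cdot Jk|\,|\hat\varrho(k)|+C\theta\Big\}\,.
\]
Splitting the integral in \eqref{energy} at $|k|=1/D$ and at $|k|=\theta$ respectively, we find
\[
\E(\eta')\le C\log D=o(N\ell)\,,\qquad\E(\eta^h)\le\ell+C\,.
\]

The number $\la\Ex\eta^h,\chi\ra$ is the difference of two averages of $\beta^h\cdot\nabla^\perp\chi$. One is taken with respect to a density bounded by $C\theta^2$, the other along the step. By the Poincar\'e and trace inequalities, this difference is at most $C$ times the $L^2$ norm of $\nabla^2\chi$ on a disc of radius $C/\theta$ around the midpoint. These discs have bounded overlap, so $\E(\sum_h\Ex\eta^h)\le Cn$. By independence,
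\[
\Ex\,\E\Big(\sum_h\eta^h\Big)\le\E\Big(\sum_h\Ex\eta^h\Big)+\sum_h\Ex\,\E(\eta^h)\le n(\ell+C)\,.
\]
We add $\eta'$ by the triangle inequality for $\E^{1/2}$. The core energy is at most $CN$. Therefore
\begin{equation}\label{mean}
\Ex H(\xi,1)\le n\ell+o(N\ell)\,.
\end{equation}
Since $n\le\W N$, this completes the proof of (i).

\medskip\noindent\textbf{Step 3.} \emph{Adding the thermal fluctuations.}
\medskip

\noindent Let $\Lambda$ contain $y_0$ and all the $U_h$. Let $X\in\Sb^\Lambda$ be independent of $\xi$, with law $e^{-H(\cdot,0)/T}/\mathcal Z_\Lambda(0)$. We write $\Ent$ for the Shannon entropy. By the Gibbs variational principle,
\begin{align*}
\log\mathcal Z_\Lambda(1)&\ge\Ent(X+\xi)-\Ex H(X+\xi,1)/T\,,\\
\log\mathcal Z_\Lambda(0)&=\Ent(X)-\Ex H(X,0)/T\,.
\end{align*}
As $X$ is symmetric and $H$ is quadratic, $\Ex H(X+\xi,1)=\Ex H(X,0)+\Ex H(\xi,1)$. Moreover
\[
\Ent(X+\xi)=\Ent(X)+\Ent(\xi)-\Ent(\xi\mid X+\xi)\,,
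\]
and $\Ent(\xi)\ge n(2\ell-C)$. With \eqref{mean} and the subadditivity of conditional entropy, this gives
\begin{equation}\label{var}
F(\sigma)\le F_\Lambda(\sigma)\le(1-2T)\,n\ell+T\sum_{h=1}^n\Ent(y_h\mid X+\xi)+o(N\ell)\,,
\end{equation}
where the error term does not depend on $\Lambda$.

\medskip\noindent\textbf{Step 4.} \emph{Locating the dislocations.}
\medskip

\noindent Assume first that $T<1/2$. Fix $\delta>0$, and $u\in(0,1)$ with $(1-u)^2>2T$. Fix also $h$. Let $d$ range over the powers of $2$ in $[d_0,R/4]$, where $d_0$ is a large constant. For $y\in U_h$, let $\chi_{y,d}$ be given by Lemma \ref{lem:test} with centre $y$, vector $\beta^h$ and radii $1$ and $d$. Define the linear functional
\[
S_{y,d}(b):=\sum_x\big\la[b(x)]_{x,1},\chi_{y,d}\big\ra\,.
\]
On neutral configurations $S_{y,d}^2\le\|\chi_{y,d}\|^2H(\cdot,0)$, and $\|\chi_{y,d}\|^{-2}\ge\log d-C$. Lemma \ref{lem:rsd} (i) and the exponential Markov inequality give, for $0<s\le1$,
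\begin{equation}\label{tail}
\Pb\big(\pm S_{y,d}(X)\ge s\big)\le\exp\Big(-\frac{s^2}{T\|\chi_{y,d}\|^2}\Big)\le Cd^{-s^2/T}\,.
\end{equation}
The only dislocation of $\xi$ whose core can meet $B_d(y)$ is the one at $y_h$. Hence $S_{y,d}(\xi)=1$ if $y=y_h$, and $S_{y,d}(\xi)=0$ if $|y-y_h|\ge2d$.

Consider the list of candidates
\[
\mathcal L:=\big\{y\in U_h\colon S_{y,d}(X+\xi)\ge1-u\text{ for all }d\big\}\,,
\]
which is a function of $X+\xi$. We condition on $\xi$ and use \eqref{tail}. For $d_0$ large enough,
\[
\Pb(y_h\notin\mathcal L)\le C\sum_dd^{-u^2/T}\le\delta\,.
\]
If $y\in U_h$ and $|y-y_h|\ge4d_0$, we can choose $d$ between $|y-y_h|/4$ and $|y-y_h|/2$. This shows that
\[
\Pb(y\in\mathcal L\mid\xi)\le C|y-y_h|^{-(1-u)^2/T}\,.
\]
The exponent is larger than $2$, so $\Ex\#\mathcal L\le C$. We now argue as in Fano's inequality, revealing whether or not $y_h\in\mathcal L$:
\[
\Ent(y_h\mid X+\xi)\le\log2+\delta\log\#U_h+\log(1+\Ex\#\mathcal L)\le2\delta\ell+C\,.
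\]
We insert this in \eqref{var}, use $n\le\W N$, and let $\delta\to0$. This proves (iii) for $T<1/2$.

Finally let $T\ge1/2$, and take $T'<1/2$. By Remark \ref{rem:mono}, the free energy at temperature $T$ is at most $T/T'$ times the free energy at temperature $T'$. So the upper limit in (iii) is at most $(T/T')(1-2T')\W$, and we let $T'\uparrow1/2$.
\end{proof}

\section{Conclusions and perspectives}\label{sec:concl}

We have shown that the energy of linearised polycrystals, obtained in \cite{FPP} by minimisation, also governs the equilibrium free energy. At small fugacity the leading effect of the temperature is the factor $1-T/T_m$. The anisotropy $\f$ and the law $\theta|\log\theta|$ are unchanged. For every $T<T_m$, small angle boundaries have positive surface tension if the fugacity is small enough. For $T\ge T_m$ the Read--Shockley term disappears, whatever the core energy is.

The two bounds in Theorem \ref{thm:main} agree only in the limit of vanishing fugacity. At fixed fugacity we expect that the limit exists, and is given by \eqref{fhm} with $Y$ replaced by the renormalised Young modulus of \cite{NH}. We have not proved this. Above $T_m$ we have only shown that the surface tension is $o(\theta|\log\theta|)$, whereas it should vanish identically.

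Our results concern the free energy and not the typical configurations. It would be interesting to prove that the rescaled rotation field concentrates on the minimisers of the limit energy, and to understand whether entropy selects among them when they are not unique.

Finally, the quadratic form of the energy is essential in Lemma \ref{lem:dil}. An extension to the nonlinear models of \cite{LL,FGS} would require a substitute for this inequality.

\end{document}
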